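\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),itemsep=1mm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sphere}{\widehat{\C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimuB}{\overline{\dim}_{\mathrm B}}
\newcommand{\dimAs}{\dim_{\mathrm A}^{\theta}}
\newcommand{\dimqA}{\dim_{\mathrm{qA}}}
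\newcommand{\CdimH}{\operatorname{Cdim}_{\mathrm H}}
\newcommand{\CdimuB}{\operatorname{C\overline{dim}}_{\mathrm B}}
\newcommand{\CdimAs}{\operatorname{Cdim}_{\mathrm A}^{\theta}}
\newcommand{\CdimqA}{\operatorname{Cdim}_{\mathrm{qA}}}

\title[Conformal dimension and H\"older domains]{Conformal dimension of boundaries of H\"older domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A planar domain is H\"older if its quasihyperbolic metric grows at most logarithmically towards the boundary. For a simply connected domain, this means that the Riemann map is H\"older continuous.

We prove that the boundary of every H\"older domain has conformal dimension at most $1$. This was previously known for John domains. The bound holds for the conformal Hausdorff and box dimensions, and for the whole conformal Assouad spectrum. In particular, $\SLE_\kappa$ curves with $\kappa<4$ and connected Julia sets of Collet--Eckmann polynomials have conformal dimension $1$.

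The result is sharp in two ways. If the logarithmic growth is relaxed by any unbounded factor, then the conformal dimension can be $2$. There is also a H\"older domain whose boundary has conformal quasi-Assouad dimension $2$, which answers a question of Fraser \& Tyson.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A basic problem in quasiconformal geometry is to decide how much of the dimension of a fractal can be removed by a deformation which roughly preserves shapes. What remains is the conformal dimension of Pansu \cite{Pan}; see \cite{MT} for background. The known methods for computing it work best for sets which are equally regular at all locations and scales. Random sets and non-uniformly hyperbolic Julia sets are not of this kind, and far less is known about them. Values have recently been found for the Brownian graph by Binder, Hakobyan \& Li \cite{BHL}, and for the Brownian sphere and tree by Miller \& Tian \cite{MT1,MT2}.

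We first fix the terminology. A homeomorphism $f\colon(X,d)\to(Y,d')$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
 \frac{d'(f(x),f(y))}{d'(f(x),f(z))}\le\eta\Bigl(\frac{d(x,y)}{d(x,z)}\Bigr)\qquad\text{whenever }x\ne z.
\]
The \emph{conformal dimension} $\CdimH X$ is the infimum of $\dimH Y$ over all quasisymmetric images $Y$ of $X$.

Let $X$ be compact, and write $N_r(E)$ for the least number of closed $r$-balls needed to cover $E$. For $\theta\in(0,1)$, the (upper) \emph{Assouad spectrum} $\dimAs X$ is the infimum of those $s$ for which there is a constant $C$ with
\[
 N_r\bigl(\overline B(x,R)\bigr)\le C(R/r)^s\qquad\text{for all $x\in X$, $0<R\le 1$ and $0<r\le R^{1/\theta}$.}
\]
The \emph{quasi-Assouad dimension} is $\dimqA X=\lim_{\theta\to1}\dimAs X$. Following Fraser \& Tyson \cite{FT}, we use these and the upper box dimension in place of $\dimH$ to define $\CdimAs$, $\CdimqA$ and $\CdimuB$. All of these quantities are monotone under inclusion, and
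\begin{equation}\label{e:order}
 \CdimH X\le\CdimuB X\le\CdimAs X\le\CdimqA X.
\end{equation}

\subsection{H\"older domains}
Equip $\sphere$ with the spherical metric $|dz|/(1+|z|^2)$. Let $\Omega\subsetneq\sphere$ be a domain with a base point $z_0$, and let $d_\Omega(z)$ be the spherical distance from $z$ to $\partial\Omega$. The \emph{quasihyperbolic length} of a path in $\Omega$ is the integral of $1/d_\Omega$ against spherical arc length. We write $h_\Omega(z)$ for the infimum of the quasihyperbolic lengths of paths from $z_0$ to $z$.

\begin{definition}
We call $\Omega$ a \emph{H\"older domain} if there is a constant $A\ge 1$ such that
\begin{equation}\label{e:holder}
 h_\Omega(z)\le A\log^+\frac1{d_\Omega(z)}+A\qquad\text{for all }z\in\Omega.
\end{equation}
\end{definition}

This property does not depend on $z_0$, and it is preserved by bi-Lipschitz maps of the sphere. By a theorem of Becker \& Pommerenke \cite{BP}, a bounded simply connected domain in $\C$ is H\"older if and only if its Riemann map is H\"older continuous on the unit disc. The boundary of a H\"older domain has Hausdorff dimension less than $2$ \cite{JM,KR}, although it can be arbitrarily close to $2$.

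The closest earlier result concerns the smaller class of John domains. Kinneberg \cite{Kin} proved that a uniformly perfect boundary of a planar John domain has conformal dimension $0$ or $1$, even in the Ahlfors regular sense. His proof builds on the cut point criterion of Carrasco Piaggio \cite{Car2}. However, the John condition is a requirement at every location and scale, and it excludes the main examples from probability and dynamics. The natural question left by \cite{Kin} is whether the boundary of a H\"older domain must have conformal dimension at most $1$. To our knowledge this has remained open, even for Jordan domains and for the special case of $\SLE$.

This article makes three contributions.
\begin{enumerate}[label=\arabic*.]
 \item We give a criterion for a planar compact set to have conformal dimension at most $1$, which tolerates arbitrary behaviour on a small proportion of scales.
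 \item We verify the criterion for all H\"older domains, and apply it to $\SLE$ and to Julia sets.
 \item We show that neither the hypothesis nor the conclusion can be improved in the natural ways.
\end{enumerate}

\subsection{Scale windows and accessibility}\label{ss:windows}
We borrow the language of scale windows from Banaji, Rutar \& Troscheit \cite{BRT}, who study a set through the windows of scales between $R$ and $R^{1+\phi(R)}$. For Galton--Watson trees, they show that exceptional growth is confined to windows with $\phi$ of order at most
\[
 \psi(R)=\frac{\log\log(1/R)}{\log(1/R)}.
\]
The reason is a mismatch between two rates. If we measure cost by negative log-probability, then exceptional growth through $L$ levels has a cost which is exponential in $L$. On the other hand, a tree of depth $k$ has only $e^{O(k)}$ vertices, so it can only afford a cost of $O(k)$.

H\"older domains have the same mismatch, with quasihyperbolic length as the cost. A path can approach any boundary point to within $e^{-k}$ at cost $O(k)$. But if it descends from scale $R$ to scale $e^{-L}R$ without meeting a hole of radius $e^{-\eps L}R$, then it pays at least a multiple of $e^{\eps L}$. Such windows therefore have length $O(\log k)$, which is again the threshold $\psi$. Moreover, once $L$ is large they make up only a small proportion of the windows around any point. A quasisymmetry must be built from windows of bounded length, so it is this averaged statement that we use.

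Throughout, $B(x,r)$ and $\dist$ refer to the Euclidean metric unless stated otherwise.

\begin{definition}\label{d:access}
Let $X\subset\C$ be compact with $\diam X<1$. Fix $\eps,\delta\in(0,1)$ and an integer $q\ge2$, and write $r_j=\delta^j$. A point $x\in X$ is \emph{accessible at level} $j\geq 0$ if there is a path $\gamma$ in $\overline B(x,r_j)$ such that:
\begin{enumerate}
 \item $\gamma$ starts in $\overline B(x,r_{j+1})$;
 \item $\gamma$ ends at a point $z$ with $\dist(z,X)\ge\delta^\eps r_j$;
 \item $\dist(\gamma,X)\ge r_{j+q}$.
\end{enumerate}
We say that $X$ is \emph{accessible in the mean} if for every $\eps\in(0,1)$ there are arbitrarily small $\delta$ for which we can find $q$ and $C_0$ such that
\begin{equation}\label{e:mean}
 \#\{0\le j<k: x\text{ is not accessible at level }j\}\le\eps k+C_0
\end{equation}
for all $x\in X$ and $k\ge1$.
\end{definition}

It is important that $q$ is chosen after $\delta$. The path may pass through gaps which are far narrower than the bottom scale of the window.

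\subsection{Main results for general sets}
Our main result answers the question above.

\begin{itheorem}\label{it:holder}
Let $\Omega\subsetneq\sphere$ be a H\"older domain. Then for all $\theta\in(0,1)$,
\[
 \CdimH\partial\Omega\le\CdimuB\partial\Omega\le\CdimAs\partial\Omega\le1.
\]
If $\partial\Omega$ is not totally disconnected, then all three quantities equal $1$.
\end{itheorem}

No assumption is made on the connectivity of $\Omega$ or on its complement. Since conformal dimension takes no values in $(0,1)$ \cite{Kov}, we always have $\CdimH\partial\Omega\in\{0,1\}$. We deduce Theorem~\ref{it:holder} in Section~\ref{ss:budget} from the following criterion.

\begin{itheorem}\label{it:criterion}
Let $X\subset\C$ be accessible in the mean, and let $\eps\in(0,1/4]$. Then there are a metric $d$ on $X$ and a constant $C$ such that:
\begin{enumerate}
 \item the identity map $X\to(X,d)$ is quasisymmetric with $\eta(t)=C\max\{t^{1/2},t^2\}$;
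 \item in the metric $d$, for all $x\in X$ and $0<r\le R\le1$,
 \begin{equation}\label{e:cover}
  N_r\bigl(\overline B_d(x,R)\bigr)\le C R^{-2\eps}\Bigl(\frac Rr\Bigr)^{1+4\eps}.
 \end{equation}
\end{enumerate}
In particular, $\CdimAs X\le1$ for all $\theta\in(0,1)$.
\end{itheorem}

The proof occupies Section~\ref{s:criterion} and draws on several earlier ideas. The construction of a metric from weights on a sequence of nets is due to Keith \& Kleiner and to Carrasco Piaggio \cite{Car1}; Miller \& Tian \cite{MT1,MT2} use it for random spaces. Cutting annuli with curves through the domain is the strategy of \cite{Kin}. Counting good scales along quasihyperbolic geodesics goes back to the work of Koskela \& Rohde on mean porosity \cite{KR}.

There are two new points. First, the weights at one level are tested only against chains which are $q$ levels finer, so that narrow gaps cost nothing in dimension. Second, we make no attempt to cut the inaccessible parts of the set. We instead control them by a first moment sum over a tree, in the spirit of the Borel--Cantelli lemma of \cite{BRT}.

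Next, we show that Theorem~\ref{it:holder} is sharp.

\begin{itheorem}\label{it:sharp}
\leavevmode
\begin{enumerate}
 \item Let $\omega\colon[0,\infty)\to[1,\infty)$ increase to infinity. There are a domain $\Omega$ and a constant $C$ such that $h_\Omega(z)\le t\,\omega(t)+C$ for all $z\in\Omega$, where $t=\log^+(1/d_\Omega(z))$, and yet $\CdimH\partial\Omega=2$.
 \item There is a H\"older domain $\Omega$ with $\CdimqA\partial\Omega=2$.
\end{enumerate}
\end{itheorem}

Both examples are complements of homogeneous Moran sets, and they are constructed in Section~\ref{s:moran}. Fraser \& Tyson \cite[\S1.2]{FT} ask whether the limit $\theta\to1$ may be exchanged with the infimum over quasisymmetric maps. Theorems~\ref{it:holder} and~\ref{it:sharp} show that it may not: the second example satisfies
\[
 \lim_{\theta\to1}\CdimAs\partial\Omega\le1<2=\CdimqA\partial\Omega.
\]

\subsection{Main results for specific sets}
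We now describe two families of examples. The proofs are in Section~\ref{ss:applications}.

\subsubsection{Schramm--Loewner evolution}
Let $\gamma$ be a chordal $\SLE_\kappa$ in the upper half-plane $\HH$, with hulls $(K_t)_{t\geq 0}$. For $\kappa\le4$ the curve is simple \cite{RS} and has Hausdorff dimension $1+\kappa/8$ \cite{Bef}. Cai, Li \& Mesikepp \cite{CLM} proved that it is almost surely not a quasiarc, so no quasisymmetry maps it onto an interval. Nevertheless, its dimension can be brought arbitrarily close to that of an interval.

\begin{icorollary}\label{ic:sle}
Let $0<\kappa<4$. Almost surely, $\CdimH\gamma[t_1,t_2]=1$ for all $0\le t_1<t_2<\infty$. If $\kappa>4$ and $t>0$, then almost surely the frontier $\overline{K_t}\cap\overline{\HH\setminus K_t}$ has conformal dimension $1$.
\end{icorollary}

This contrasts with the Brownian graph, whose dimension cannot be lowered at all \cite{BHL}. Our result does not cover $\kappa=4$, where the complement of the curve is not H\"older, or the full trace for $4<\kappa<8$.

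\begin{question}
Are the arcs of $\SLE_4$ almost surely accessible in the mean?
\end{question}

\subsubsection{Julia sets}
Let $P$ be a polynomial of degree at least $2$ with no parabolic cycles. It is \emph{Collet--Eckmann} if $|(P^n)'(P(c))|$ grows exponentially for every critical point $c$ in the Julia set $J(P)$ whose forward orbit contains no further critical point. The basin of infinity is a John domain precisely when $P$ is semi-hyperbolic \cite{CJY}, and this is the case treated in \cite{Car2,Kin}. Collet--Eckmann polynomials are allowed to have recurrent critical points in their Julia sets.

\begin{icorollary}\label{ic:julia}
If $P$ is a Collet--Eckmann polynomial, then $\CdimH J(P)\le1$, with equality when $J(P)$ is connected. In particular, $\CdimH J(z^2+c)=1$ for almost every $c$ with respect to harmonic measure on the boundary of the Mandelbrot set.
\end{icorollary}

\section{Lowering the dimension of accessible sets}\label{s:criterion}
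In this section we prove Theorem~\ref{it:criterion}. Fix $X$ and $\eps\in(0,1/4]$. Let $\delta\le10^{-5}$, $q$ and $C_0$ be such that \eqref{e:mean} holds. We will require $\delta$ to be small in terms of $\eps$ in Section~\ref{ss:count}. Within the proofs, $C$ denotes an absolute constant which may change from line to line. The implicit constants in $\lesssim$ and $\approx$ may depend on $\eps$, $\delta$, $q$ and $C_0$.

For $j\ge0$, let $V_j$ be a maximal subset of $X$ whose points are at mutual distance at least $r_j$. We call its elements \emph{vertices}, and we regard vertices of different levels as distinct. Note that $V_0$ is a single point. For $x\in X$, choose $v_j(x)\in V_j$ with $|x-v_j(x)|<r_j$. Finally, set
\begin{equation}\label{e:Lambda}
 \Lambda=\Bigl\lfloor\frac1{100\delta}\Bigr\rfloor,\qquad\text{so that}\qquad \delta^2\le\frac1\Lambda\le200\delta\le\delta^{1/2}.
\end{equation}

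\subsection{Cutting annuli}
A vertex $w\in V_{j+1}$ is \emph{open} if $\overline B(w,11r_{j+1})$ contains a point of $X$ which is accessible at level $j$. Otherwise it is \emph{blocked}.

A \emph{chain} is a finite sequence of points of $X$ in which consecutive points are distinct, and its \emph{steps} are the pairs of consecutive points. A chain \emph{crosses} $v\in V_j$ if it starts in $B(v,r_j)$ and ends outside $B(v,10r_j)$.

The next lemma is the only place where the topology of the plane is used. It says that a fine crossing chain must visit $\Lambda$ well-separated vertices from a fixed set, and that this set contains few open vertices.

\begin{lemma}\label{l:cut}
For each $v\in V_j$ there is a set $S(v)\subset V_{j+1}\cap B(v,8r_j)$ with the following properties.
\begin{enumerate}
 \item $S(v)$ contains at most $C\delta^{-1-2\eps}$ open vertices.
 \item Suppose a chain crosses $v$ and all of its steps have length at most $r_{j+q}$. Then there are $\Lambda$ vertices $w\in S(v)$, at mutual distance at least $60r_{j+1}$, such that each ball $B(w,r_{j+1})$ contains a point of the chain.
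\end{enumerate}
\end{lemma}

\begin{proof}
Write $r=r_j$ and $r'=r_{j+1}$. For each open vertex $w\in V_{j+1}\cap B(v,8r)$, fix a path $\gamma_w$ given by Definition~\ref{d:access}. This path starts within $12r'$ of $w$, stays within $r+11r'$ of $w$, and has distance at least $r_{j+q}$ from $X$. It ends at a point $z_w\in B(v,10r)$ with $\dist(z_w,X)\ge\delta^\eps r$.

Partition the plane into half-open squares of side $\delta^\eps r/2$. Put two such vertices $w,w'$ in the same \emph{class} if $z_w$ and $z_{w'}$ lie in the same square. There are at most $C\delta^{-2\eps}$ classes. If $w$ and $w'$ are in the same class, then the segment $[z_w,z_{w'}]$ has distance at least $\delta^\eps r/2\ge r_{j+q}$ from $X$.

For $0\le i<\Lambda$, let $\Gamma_i$ be the boundary of the axis-parallel square with centre $v$ and half-side $4r+100ir'\le5r$. We modify each of these curves so that it mostly avoids $X$.

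Let $I$ be an oriented side of $\Gamma_i$. For a class $\mathcal C$, let $P_{\mathcal C}$ be the compact set of points of $I$ at distance at most $2r'$ from some vertex of $\mathcal C$. Begin at the initial point of $I$ with all classes unused, and repeat the following step. Walk along $I$ to the first point $p$, possibly the current one, which lies in $P_{\mathcal C}$ for an unused class $\mathcal C$. If there is no such point, walk to the end of $I$ and stop. Otherwise, let $p'$ be the last point of $P_{\mathcal C}$, and choose $w,w'\in\mathcal C$ with $|p-w|\le2r'$ and $|p'-w'|\le2r'$. Travel from $p$ to $p'$ by the following detour:
\begin{itemize}
 \item along a segment from $p$ to the start of $\gamma_w$;
 \item along $\gamma_w$, then $[z_w,z_{w'}]$, then $\gamma_{w'}$ in reverse;
 \item along a segment from the start of $\gamma_{w'}$ to $p'$.
\end{itemize}
Call $p$ and $p'$ \emph{gates}, mark $\mathcal C$ as used, and continue from $p'$.

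Each class is used at most once, so the procedure terminates. Doing this on all four sides gives a closed curve $\widetilde\Gamma_i$ with at most $C\delta^{-2\eps}$ gates, all of which lie on $\Gamma_i$. The first and last segments of a detour have length at most $14r'$. A point which we pass while walking along $I$, and which is not a gate, lies in none of the sets $P_{\mathcal C}$. Therefore each $y\in\widetilde\Gamma_i$ satisfies at least one of the following:
\begin{enumerate}[label=(\alph*)]
 \item $\dist(y,X)\ge r_{j+q}$;
 \item $y$ is within $14r'$ of a gate of $\widetilde\Gamma_i$;
 \item $y\in\Gamma_i$, and every vertex of $V_{j+1}$ within $2r'$ of $y$ is blocked.
\end{enumerate}

The path replacing $I$ has the same endpoints as $I$, and it lies in the closed $2r$-neighbourhood of $I$. This neighbourhood is convex. It is disjoint from $B(v,r)$, and it is contained in $B(v,10r)$ since $5\sqrt2+2<10$. Hence $\widetilde\Gamma_i$ is homotopic to $\Gamma_i$ in $B(v,10r)\setminus B(v,r)$. In particular, it has winding number $\pm1$ about each point of $B(v,r)$, and winding number $0$ about each point outside $B(v,10r)$.

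Now let $S(v)$ consist of all vertices of $V_{j+1}$ within $20r'$ of a gate, together with all blocked vertices of $V_{j+1}$ within $20r'$ of some $\Gamma_i$. Then $S(v)\subset B(v,8r)$. There are at most $C\Lambda\delta^{-2\eps}$ gates in total, and each has at most $C$ vertices near it. This proves (i).

To prove (ii), join the consecutive points of the chain by segments. By the winding number computation, the resulting path meets $\widetilde\Gamma_i$ at some point $y$. There is a point $x$ of the chain with $|x-y|\le r_{j+q}/2$, so (a) fails. Let $w_i=v_{j+1}(x)$, so that $|w_i-y|<2r'$. In both of the cases (b) and (c), the vertex $w_i$ belongs to $S(v)$ and lies within $20r'$ of $\Gamma_i$. The curves $\Gamma_i$ are at mutual distance at least $100r'$, so the $w_i$ are at mutual distance at least $60r'$.
\end{proof}

\subsection{Weights and the new metric}
For $v\in V_j$ and $w\in V_{j+1}$ with $|v-w|\le10r_j$, set
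\[
 \sigma(v,w)=\begin{cases}1/\Lambda&\text{if }w\in S(v),\\ \delta^2&\text{otherwise.}\end{cases}
\]
Give the vertex in $V_0$ weight $\rho=1$, and define inductively for $w\in V_{j+1}$
\begin{equation}\label{e:rho}
 \rho(w)=\max\{\sigma(v,w)\rho(v):v\in V_j,\ |v-w|\le10r_j\}.
\end{equation}
Choose one vertex attaining the maximum and call it the \emph{parent} of $w$. This makes the set of all vertices into a tree. We count each vertex among its own descendants. Summing a geometric series, we see that
\begin{equation}\label{e:desc}
 |v-w|\le11r_j\qquad\text{whenever $w$ is a descendant of $v\in V_j$.}
\end{equation}
For $x\in X$, write $\rho_j(x)=\rho(v_j(x))$. Observe that $\rho_j(x)\le\Lambda^{-j}$.

\begin{lemma}\label{l:harnack}
\leavevmode
\begin{enumerate}
 \item If $v,v'\in V_j$ and $|v-v'|\le20r_j$, then $\rho(v')\ge\delta^2\rho(v)$.
 \item If $x\in X$ and $j\le k$, then
 \[
  \delta^{2(k-j)}\le\frac{\rho_k(x)}{\rho_j(x)}\le\delta^{-2}\Lambda^{-(k-j)}.
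 \]
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i) by induction, the case $j=0$ being trivial. Let $w,w'\in V_{j+1}$ satisfy $|w-w'|\le20r_{j+1}$, and let $v$ be the parent of $w$. If $w\in S(v)$, then $|w'-v|\le8r_j+20r_{j+1}\le10r_j$, and so
\[
 \rho(w')\ge\delta^2\rho(v)\ge\delta^2\rho(w).
\]
Otherwise $\rho(w)=\delta^2\rho(v)$. The vertex $v'=v_j(w')$ satisfies $|v'-v|\le12r_j$, so by \eqref{e:rho} and the inductive hypothesis,
\[
 \rho(w')\ge\delta^2\rho(v')\ge\delta^4\rho(v)=\delta^2\rho(w).
\]

The lower bound in (ii) follows from \eqref{e:rho}, since $|v_i(x)-v_{i+1}(x)|\le2r_i$ for all $i$. For the upper bound, let $v\in V_j$ be the ancestor of $v_k(x)$. Then $\rho_k(x)\le\Lambda^{-(k-j)}\rho(v)$. Moreover $|v-v_j(x)|\le13r_j$ by \eqref{e:desc}, so (i) gives $\rho(v)\le\delta^{-2}\rho_j(x)$.
\end{proof}

For distinct $x,y\in X$, let $n(x,y)\geq 0$ be the integer $n$ with $r_{n+1}<|x-y|\le r_n$. The \emph{cost} of the step $(x,y)$ is $\max\{\rho_n(x),\rho_n(y)\}$, where $n=n(x,y)$. The cost of a chain is the sum of the costs of its steps.

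In the following lemma, the parameter $q$ affects only the constant, and the constant does not deteriorate in the induction.

\begin{lemma}\label{l:cross}
Every chain which crosses a vertex $v$ has cost at least $\delta^{2q+2}\rho(v)$.
\end{lemma}

\begin{proof}
Fix a chain. We prove the statement for all of its sub-chains of consecutive points and all $v\in V_j$, by downward induction on $j$. Suppose a sub-chain crosses $v\in V_j$. Shortening it if necessary, we may assume that all of its points except the last lie in $B(v,10r_j)$.

First suppose that it has a step $(x,y)$ of length greater than $r_{j+q}$. This is automatic when $j$ is large, which starts the induction. Then $n=n(x,y)<j+q$. By Lemma~\ref{l:harnack}~(ii), applied separately for $n\le j$ and for $n>j$, we have $\rho_n(x)\ge\delta^{2q}\rho_j(x)$. Since $|v_j(x)-v|\le11r_j$, Lemma~\ref{l:harnack}~(i) gives $\rho_j(x)\ge\delta^2\rho(v)$. Thus this step alone has the required cost.

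Otherwise, let $w_1,\dots,w_\Lambda\in S(v)$ be given by Lemma~\ref{l:cut}~(ii). For each $i$, follow the sub-chain from a point in $B(w_i,r_{j+1})$ until it first leaves $B(w_i,10r_{j+1})$. It does leave, because this ball is contained in $B(v,10r_j)$. We obtain a sub-chain which crosses $w_i$ and lies in $B(w_i,11r_{j+1})$. These balls are disjoint, so the $\Lambda$ sub-chains have no step in common. By the inductive hypothesis and \eqref{e:rho}, their total cost is at least
\[
 \sum_{i=1}^\Lambda\delta^{2q+2}\rho(w_i)\ge\delta^{2q+2}\rho(v).\qedhere
\]
\end{proof}

Let $d(x,y)$ be the infimum of the costs of chains from $x$ to $y$, with $d(x,x)=0$.

\begin{proposition}\label{p:metric}
The function $d$ is a metric on $X$, and for $x\ne y$,
\begin{equation}\label{e:comparable}
 d(x,y)\approx\rho_{n(x,y)}(x).
\end{equation}
Moreover, the identity map $X\to(X,d)$ is quasisymmetric with $\eta(t)$ a constant multiple of $\max\{t^{1/2},t^2\}$.
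\end{proposition}

\begin{proof}
Symmetry and the triangle inequality are clear. Let $n=n(x,y)$. The chain with a single step, together with Lemma~\ref{l:harnack}~(i), shows that $d(x,y)\le\delta^{-2}\rho_n(x)$. Since $|x-y|>r_{n+1}>11r_{n+2}$, every chain from $x$ to $y$ crosses $v_{n+2}(x)$. Hence by Lemmas~\ref{l:cross} and~\ref{l:harnack},
\[
 d(x,y)\ge\delta^{2q+2}\rho_{n+2}(x)\ge\delta^{2q+6}\rho_n(x).
\]
This proves \eqref{e:comparable}, and in particular $d$ is a metric.

Now let $z\ne x$, and write $n'=n(x,z)$ and $t=|x-y|/|x-z|$. Then $\delta^{n-n'}\le t/\delta$. By \eqref{e:comparable}, Lemma~\ref{l:harnack}~(ii) and \eqref{e:Lambda},
\[
 \frac{d(x,y)}{d(x,z)}\lesssim\frac{\rho_n(x)}{\rho_{n'}(x)}\lesssim\max\bigl\{\delta^{(n-n')/2},\delta^{2(n-n')}\bigr\}\lesssim\max\{t^{1/2},t^2\}.\qedhere
\]
\end{proof}

\subsection{Summing over the tree}\label{ss:count}
It remains to estimate the size of $(X,d)$. A vertex may have many blocked children, but no branch of the tree contains many blocked vertices. Set $s=1+4\eps\leq 2$.

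\begin{lemma}\label{l:sum}
Suppose $\delta$ is sufficiently small, depending only on $\eps$. Then for all $v\in V_j$,
\[
 \sum_{w\text{ a descendant of }v}\rho(w)^s\le2\,\delta^{-\eps j-C_0}\rho(v)^s.
\]
\end{lemma}

\begin{proof}
Let $\chi(w)=1$ if $w$ is blocked, and $\chi(w)=0$ if $w$ is open. Any vertex $u$ has at most $C\delta^{-2}$ children. We divide them into the open vertices of $S(u)$, the blocked vertices of $S(u)$, and the rest. By Lemma~\ref{l:cut}~(i) and \eqref{e:Lambda},
\begin{equation}\label{e:onestep}
 \sum_{w\text{ a child of }u}\sigma(u,w)^s\delta^{\chi(w)}
 \le C\bigl(\delta^{-1-2\eps}\delta^s+\delta^{-2}\delta^{s+1}+\delta^{-2}\delta^{2s}\bigr)\le C\delta^{2\eps}.
\end{equation}
The constant is absolute, and in particular it does not depend on $q$. We take $\delta$ so small that the right-hand side is at most $\delta^\eps/2$.

Let $w\in V_k$ be a descendant of $v$, and let $b(w)$ be the number of blocked vertices on the branch from $v$ to $w$, not counting $v$. If the vertex of level $i+1$ on this branch is blocked, then by \eqref{e:desc} the point $w\in X$ is not accessible at level $i$. Therefore \eqref{e:mean} gives $b(w)\le\eps k+C_0$. Summing over the descendants of $v$ in $V_k$ and iterating \eqref{e:onestep},
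\[
 \sum_w\rho(w)^s\le\delta^{-\eps k-C_0}\sum_w\rho(w)^s\delta^{b(w)}
 \le\delta^{-\eps k-C_0}\Bigl(\frac{\delta^\eps}2\Bigr)^{k-j}\rho(v)^s
 =2^{-(k-j)}\delta^{-\eps j-C_0}\rho(v)^s.
\]
The claim follows by summing over $k\ge j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{it:criterion}]
By Definition~\ref{d:access}, we may take $\delta$ small enough for Lemma~\ref{l:sum}. Part (i) is Proposition~\ref{p:metric}.

For (ii), fix $x\in X$ and $0<r\le R\le1$. Let $j$ be the largest integer with $\rho_j(x)\ge C_1R$, or let $j=0$ if there is none. Here $C_1\approx 1$ is a large constant, chosen as follows. If $|x-y|>r_j$, then $n(x,y)<j$, so $d(x,y)\gtrsim\rho_j(x)\geq C_1R$ by \eqref{e:comparable} and Lemma~\ref{l:harnack}. We take $C_1$ so large that this forces $d(x,y)>R$. Thus
\[
 \overline B_d(x,R)\subset\overline B(x,r_j)\qquad\text{and}\qquad\rho_j(x)\approx R,
\]
where the second statement follows from the maximality of $j$ and Lemma~\ref{l:harnack}~(ii).

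For all $y\in X$ and $k\geq 0$ we have $d(y,v_k(y))\lesssim\rho_k(y)$. Hence there is a constant $c_1\approx 1$ such that $\rho_k(y)\le c_1r$ implies $d(y,v_k(y))\le r$. Given $y\in\overline B_d(x,R)$, let $k\ge j$ be minimal with $\rho_k(y)\le c_1r$, and put $w(y)=v_k(y)$. Then $\rho(w(y))\gtrsim r$. Indeed, this follows from minimality if $k>j$, and from $\rho_j(y)\approx\rho_j(x)\approx R$ if $k=j$.

The closed $d$-balls of radius $r$ centred at the vertices $w(y)$ cover $\overline B_d(x,R)$. By \eqref{e:desc}, each $w(y)$ descends from a vertex $v\in V_j$ with $|v-x|\le13r_j$. There are at most $C$ such vertices $v$, and each satisfies $\rho(v)\lesssim R$. Therefore Lemma~\ref{l:sum} gives
\[
 N_r\bigl(\overline B_d(x,R)\bigr)\,r^s\lesssim\delta^{-\eps j}R^s.
\]
Since $R\lesssim\rho_j(x)\le\Lambda^{-j}\le\delta^{j/2}$, we have $\delta^{-\eps j}\lesssim R^{-2\eps}$. This proves \eqref{e:cover}.

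Finally, if $r\le R^{1/\theta}$ then $R^{-1}\le(R/r)^{\theta/(1-\theta)}$. Hence
\[
 \dimAs(X,d)\le1+4\eps+\frac{2\eps\theta}{1-\theta}.
\]
As $\eps$ was arbitrary, $\CdimAs X\le1$.
\end{proof}

\section{H\"older domains and applications}
In this section we prove Theorem~\ref{it:holder} and its corollaries.

\subsection{Accessibility of the boundary}\label{ss:budget}
Let $\Omega$ be a H\"older domain and let $X=\partial\Omega$. After a rotation of the sphere and a dilation, we may assume that $z_0=\infty$ and that $X\subset\C$ has diameter less than $1$. The spherical and Euclidean metrics are comparable within Euclidean distance $1$ of $X$. For paths in this region, the quasihyperbolic length is therefore comparable to
\[
 \ell(\gamma)=\int_\gamma\frac{|dz|}{\dist(z,X)}.
\]
We first record the standard fact that every boundary point can be approached at logarithmic cost.

\begin{lemma}\label{l:budget}
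There is a constant $A'\geq 1$ with the following property. For all $x\in X$ and $0<r<1$, there is a path $\gamma$ in $\Omega\cap\overline B(x,1)$ from $\partial B(x,1)$ to $\partial B(x,r)$ with
\[
 \ell(\gamma)\le A'\bigl(1+\log(1/r)\bigr).
\]
\end{lemma}

\begin{proof}
Pick $z\in\Omega\cap B(x,r/2)$. Take a path $\gamma$ from $\infty$ to $z$ of quasihyperbolic length at most $h_\Omega(z)+1$, and parametrize it by quasihyperbolic length. Then $h_\Omega(\gamma(t))\ge t-1$. So for $t>A+1$, \eqref{e:holder} gives
\[
 d_\Omega(\gamma(t))\le e^{-(t-A-1)/A}.
\]
The left-hand side is the spherical speed of $\gamma$. Hence the part of $\gamma$ after time $T>A+1$ has spherical length at most $Ae^{-(T-A-1)/A}$. It follows that $\gamma$ enters $\overline B(x,r)$ by time $A\log(1/r)+A''$, where $A''$ depends only on $\Omega$. Stop the path at its first entrance, and discard the part before its last preceding visit to $\partial B(x,1)$.
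\end{proof}

We can now make precise the comparison of rates from Section~\ref{ss:windows}.

\begin{proposition}\label{p:access}
The set $X$ is accessible in the mean.
\end{proposition}

\begin{proof}
Fix $\eps\in(0,1)$. Write $\delta=e^{-L}$ and $M=2A'L/\eps$. For all sufficiently large $L\geq 1$,
\begin{equation}\label{e:mismatch}
 e^{\eps L}\ge2M,
\end{equation}
since the left-hand side is exponential in $L$ and the right-hand side is linear. Fix such an $L$, and then choose $q\ge2$ with $\delta^q\le e^{-M}/(2M)$.

Let $x\in X$ and $k\ge1$. Let $\gamma$ be the path from Lemma~\ref{l:budget} with $r=r_k$, so that $\ell(\gamma)\le2A'Lk$. For $0\le j<k$, let $\gamma_j$ be the part of $\gamma$ which ends at the first visit to $\partial B(x,r_{j+1})$ and begins at the last preceding visit to $\partial B(x,r_j)$. These parts do not overlap. Hence $\ell(\gamma_j)>M$ for at most $\eps k$ values of $j$.

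Suppose that $\ell(\gamma_j)\le M$. The path $\gamma_j$ lies in $\overline B(x,r_j)$ and has Euclidean length at least $r_j/2$. By \eqref{e:mismatch}, it therefore contains a point $z$ with
\[
 \dist(z,X)\ge\frac{r_j}{2M}\ge\delta^\eps r_j.
\]
The function $\log\dist(\cdot,X)$ varies by at most $\ell(\gamma_j)$ along $\gamma_j$, so
\[
 \dist(\gamma_j,X)\ge e^{-M}\frac{r_j}{2M}\ge r_{j+q}.
\]
Following $\gamma_j$ backwards from its endpoint to $z$ shows that $x$ is accessible at level $j$. Thus \eqref{e:mean} holds with $C_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{it:holder}]
The upper bounds follow from Proposition~\ref{p:access}, Theorem~\ref{it:criterion} and \eqref{e:order}. If $\partial\Omega$ is not totally disconnected, then every homeomorphic image of it contains a non-degenerate continuum, and so has Hausdorff dimension at least $1$.
\end{proof}

\subsection{Random curves and Julia sets}\label{ss:applications}
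Both corollaries follow by combining Theorem~\ref{it:holder} with known regularity results.

\begin{proof}[Proof of Corollary~\ref{ic:sle}]
Fix $t>0$, and let $f_t\colon\HH\to\HH\setminus K_t$ be the conformal map with $f_t(z)-z\to0$ at infinity. Rohde \& Schramm \cite[Theorem~5.2]{RS} proved that for $\kappa\ne4$, the map $f_t$ is almost surely H\"older continuous on bounded subsets of $\HH$. In particular, it extends continuously to $\overline\HH$.

Choose $R$ so large that $f_t([-R,R])$ contains the frontier $\overline{K_t}\cap\overline{\HH\setminus K_t}$. Let $\Omega=f_t(\HH\cap B(0,R))$. The Riemann map of a half-disc is H\"older continuous, and hence so is the Riemann map of $\Omega$. By \cite{BP}, $\Omega$ is a H\"older domain. Its boundary contains the frontier, which therefore has conformal dimension at most $1$. The frontier also contains the non-degenerate continuum $f_t(I)$, where $I$ is any non-degenerate compact interval in the non-empty open set $\{x\in\mathbb R:f_t(x)\in\HH\}$. So its conformal dimension equals $1$.

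If $\kappa<4$, then $\gamma$ is a simple curve which meets $\mathbb R$ only at its starting point \cite[Theorem~6.1]{RS}. The frontier is then $\gamma[0,t]$. Applying the above to all integers $t\ge1$ gives the result for all arcs simultaneously.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ic:julia}]
Graczyk \& Smirnov \cite{GS} proved that the Fatou components of a Collet--Eckmann rational map are H\"older domains, in the sense of \eqref{e:holder}. Since $J(P)$ is the boundary of the basin of infinity, Theorem~\ref{it:holder} gives the first claim. The polynomial $z^2+c$ is Collet--Eckmann for almost every $c$ with respect to harmonic measure on the boundary of the Mandelbrot set \cite{GSw,Smi}. Its Julia set is connected for all such $c$, which gives the second claim.
\end{proof}

\section{Moran sets and sharpness}\label{s:moran}
In this section we prove Theorem~\ref{it:sharp}. As in \cite{BRT}, we use homogeneous Moran sets to place prescribed behaviour in prescribed windows of scales.

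Let $(m_n)_{n\ge1}$ be integers with $m_n\ge2$. Set $\ell_0=1$ and $\ell_n=\ell_{n-1}/(2m_n-1)$. Starting from $[0,1]$, divide each interval of generation $n-1$ into $2m_n-1$ closed intervals of equal length. Keep every other one, beginning with the first, and call these $m_n$ intervals generation $n$. Let $E$ be the limit set, and put
\[
 X=E\times E,\qquad\Omega=\sphere\setminus X,\qquad z_0=\infty.
\]
Then $\Omega$ is a domain with boundary $X$. A \emph{square of generation $n$} is a product of two intervals of generation $n$. Its corners belong to $X$, and it has distance at least $\ell_n$ from every other square of the same generation. Note also that $\ell_n\le3^{-n}$.

\subsection{Quasihyperbolic growth and distortion}
We first bound the cost of approaching $X$.

\begin{lemma}\label{l:moran-cost}
For all $z\in\Omega$, writing $t=\log^+(1/d_\Omega(z))$,
\[
 h_\Omega(z)\lesssim1+t+\sum_{n\le t}m_n,
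\]
where the implicit constant is absolute.
\end{lemma}

\begin{proof}
The \emph{frame} of a square of generation $n$ is the boundary of the concentric square of side $2\ell_n$. Outside the frame of $[0,1]^2$, the function $h_\Omega$ is bounded. Inside it, we may estimate quasihyperbolic length by $\int|dz|/\dist(z,X)$, and we have $\log^+(1/\dist(z,X))\le t$.

The lines containing the sides of a frame of generation $n$ have distance at least $\ell_n/2$ from $X$. So each frame has bounded quasihyperbolic length. Moreover, prolonging a side by at most $2\ell_{n-1}$ joins the frame to that of the parent square, at cost $\lesssim m_n$. Hence $h_\Omega\lesssim1+\sum_{i\le n}m_i$ on every frame of generation $n$.

Let $z=(x,y)\in[0,1]^2\setminus X$, and let $n$ be minimal such that $z$ is in no square of generation $n$. Then $\dist(z,X)\le\ell_n\le3^{-n}$, so $n\le t$. By symmetry, we may assume that $x$ lies in a gap of length $\ell_n$ which was removed at step $n$. Move $x$ to the midpoint of this gap. After moving a distance $u$, the distance to $X$ is at least $\max\{u,\dist(z,X)\}$, so this costs $\lesssim1+t$. Then move vertically to the frame of the square of generation $n-1$ which contains $z$, at cost $\lesssim m_n$. This proves the bound for $z$.

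Finally, if $z$ lies between $[0,1]^2$ and its frame, then one of its coordinates is outside $[0,1]$. Moving this coordinate away from $[0,1]$ reaches the frame at cost $\lesssim1+t$.
\end{proof}

Now let $f\colon X\to(Y,d')$ be quasisymmetric with distortion function $\eta$. For a square $Q$, write $\rho(Q)=\diam f(Q\cap X)$. The next estimate is the usual length--area argument; compare \cite{BT,Hak,AEP}.

\begin{lemma}\label{l:rows}
There is a constant $c\in(0,1)$, depending only on $\eta$, such that for all $s\in[1,2]$ and all squares $Q$ of generation $n-1$,
\[
 \sum_{Q'}\rho(Q')^s\ge c^2m_n^{2-s}\rho(Q)^s,
\]
where the sum is over the squares $Q'\subset Q$ of generation $n$.
\end{lemma}

\begin{proof}
Write $m=m_n$. Let $Q_1,\dots,Q_m$ be a horizontal row of squares of generation $n$ in $Q$, and let $a_1,\dots,a_m$ be their lower left corners. Since $|a_i-a_{i+1}|=2\ell_n$, comparison with the lower right corner of $Q_i$ gives
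\[
 d'(f(a_i),f(a_{i+1}))\le\eta(2)\rho(Q_i).
\]
Every point of $Q$ is within $3|a_1-a_m|$ of $a_1$, so $\rho(Q)\le2\eta(3)\,d'(f(a_1),f(a_m))$. Thus $\sum_i\rho(Q_i)\ge c\rho(Q)$ for some $c\in(0,1)$ depending only on $\eta$. Summing over the $m$ rows and applying H\"older's inequality,
\[
 \sum_{Q'}\rho(Q')^s\ge(m^2)^{1-s}\bigl(cm\rho(Q)\bigr)^s\ge c^2m^{2-s}\rho(Q)^s.\qedhere
\]
\end{proof}

The set $X$ is uniformly perfect, since each gap has the same length as the neighbouring intervals of its generation. A quasisymmetric map on a uniformly perfect space admits a distortion function of power type \cite[Theorem~11.3]{Hei}. Hence there is $\beta\in(0,1]$ such that for all $U\subset U'\subset X$ of positive diameter,
\begin{equation}\label{e:power}
 \Bigl(\frac{\diam U}{\diam U'}\Bigr)^{1/\beta}\lesssim\frac{\diam f(U)}{\diam f(U')}\lesssim\Bigl(\frac{\diam U}{\diam U'}\Bigr)^{\beta}.
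\end{equation}
From now on, implicit constants may depend on $f$.

\subsection{The two examples}
In the first example, the windows $[\ell_n,\ell_{n-1}]$ grow slowly. They are eventually long enough to absorb the constant in Lemma~\ref{l:rows}, but they are negligible compared with their depth.

\begin{proof}[Proof of Theorem~\ref{it:sharp}~(i)]
Choose $m_n$ non-decreasing with $m_n\to\infty$, so slowly that $m_n\le n+1$ and $m_n/\omega(n)\to0$. The bound on $h_\Omega$ then follows from Lemma~\ref{l:moran-cost}.

Let $f$ be quasisymmetric and let $s\in(1,2)$. Choose $n_0$ such that $c^2m_n^{2-s}\ge1$ for all $n>n_0$. Put unit mass on a square of generation $n_0$, and repeatedly divide the mass of each square among its children $Q'$ in proportion to $\rho(Q')^s$. By Lemma~\ref{l:rows}, the resulting measure $\mu$ on $X$ satisfies $\mu(Q)\lesssim\rho(Q)^s$ for all squares $Q$. In particular, it has no atoms.

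Let $U\subset X$ satisfy $\ell_n\le\diam U<\ell_{n-1}$. Then $U$ lies in a single square $Q$ of generation $n-1$. By \eqref{e:power},
\[
 \mu(U)\lesssim\rho(Q)^s\lesssim(n+1)^{s/\beta}\bigl(\diam f(U)\bigr)^s
 \qquad\text{and}\qquad\diam f(U)\lesssim3^{-\beta n}.
\]
Hence for every $s'<s$ we have $\mu(U)\lesssim(\diam f(U))^{s'}$, with a constant independent of $U$. The mass distribution principle gives $\dimH f(X)\ge s$. Since $s<2$ was arbitrary and $X\subset\C$, we conclude that $\CdimH X=2$.
\end{proof}

In the second example, the set has few branches for a long time and then spends its accumulated budget in a single burst.

\begin{proof}[Proof of Theorem~\ref{it:sharp}~(ii)]
Let $(p_i)$ be a sequence of integers $p_i\ge3$ in which each such integer appears infinitely often. Choose positive multiples $n_i$ of $p_i$ with $n_{i+1}\ge2n_i$. Set
\[
 m_n=\begin{cases}p_i&\text{if }n_i<n\le n_i+n_i/p_i\text{ for some }i,\\2&\text{otherwise.}\end{cases}
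\]
Then for all $N$,
\[
 \sum_{n\le N}m_n\le2N+\sum_{n_i<N}n_i\le4N.
\]
So $\Omega$ is a H\"older domain by Lemma~\ref{l:moran-cost}. Since $2m-1\le e^m$, we also have $\ell_N\ge e^{-4N}$.

Let $f$ be quasisymmetric and let $s\in(1,2)$. Fix $p\ge3$ with $c^2p^{2-s}\ge1$, and consider large $i$ with $p_i=p$. Let $Q$ be a square of generation $n_i$, and write $R=\rho(Q)$. Note that $R\to0$ as $i\to\infty$. Let $\mathcal Q$ be the family of squares of generation $n_i+n_i/p$ inside $Q$. Iterating Lemma~\ref{l:rows},
\begin{equation}\label{e:burst}
 R^s\le\sum_{Q'\in\mathcal Q}\rho(Q')^s.
\end{equation}
By \eqref{e:power}, we have $R\gtrsim e^{-4n_i/\beta}$, and $\rho(Q')\lesssim e^{-\beta n_i/p}R$ for all $Q'\in\mathcal Q$. Define $\theta\in(0,1)$ by $1/\theta=1+\beta^2/(8p)$. Then for large $i$, every $Q'\in\mathcal Q$ satisfies $\rho(Q')\le R^{1/\theta}$.

Suppose for a contradiction that $\dimAs f(X)<s'<s$. The distance between distinct squares of $\mathcal Q$ is at least their side length. So by quasisymmetry, the image of $Q'\cap X$ has distance $\gtrsim\rho(Q')$ from the images of the other squares. All of these images lie in a closed ball of radius $R$. Hence for each $r\le R^{1/\theta}$, the number of $Q'\in\mathcal Q$ with $r/2<\rho(Q')\le r$ is $\lesssim(R/r)^{s'}$. Summing over $r=2^{-k}R^{1/\theta}$ with $k\ge0$ gives
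\[
 \sum_{Q'\in\mathcal Q}\rho(Q')^s\lesssim R^s\cdot R^{(1/\theta-1)(s-s')}.
\]
This contradicts \eqref{e:burst} for large $i$. Thus $\dimqA f(X)\ge\dimAs f(X)\ge s$. Since $s<2$ was arbitrary and $X\subset\C$, we conclude that $\CdimqA X=2$.
\end{proof}

\end{document}
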